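\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{introtheorem}{Theorem}

\title{The Period Cone of Toric Asymptotically Conical $G_2$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a non-perturbative existence theorem for complete metrics with holonomy $G_2$ that are not of cohomogeneity one. We construct simply connected $7$-manifolds with a $T^3$-action and arbitrarily large Betti numbers. On these, a class in $H^3$ contains an invariant asymptotically conical torsion-free $G_2$-structure if and only if, up to sign, it is positive on a finite set of associative submanifolds. The proof is a continuity method, based on a compactness theorem for toric $G_2$-manifolds.
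\end{abstract}
\maketitle

\section{Introduction}

Complete non-compact manifolds with holonomy $G_2$ or $\operatorname{Spin}(7)$ have been obtained in two ways. The first is to impose a group action of cohomogeneity one and solve ordinary differential equations. This gave the original examples of Bryant and Salamon \cite{BS}, the asymptotically conical (AC) $G_2$-metrics of Foscolo, Haskins and Nordstr\"om \cite{FHN1}, and the $\operatorname{Spin}(7)$-metrics of Lehmann \cite{Leh} and Chi \cite{Chi}. The second is to perturb a singular or collapsed configuration \cite{Joy,FHN2,Fos}. This requires little symmetry, but only produces metrics close to the degenerate limit.

These spaces are models for singularities and backgrounds for gauge theory. Matthies, Nordstr\"om and Turner \cite{MNT} constructed $G_2$-instantons on the AC metrics of \cite{FHN1}. Chi and Sol\'e-Farr\'e \cite{CSF} classified invariant $\operatorname{Spin}(7)$-instantons, and compactified their moduli spaces, on metrics known only through their differential equations. Such work still depends on a background of cohomogeneity one, and in the AC case there has been little alternative. To our knowledge, up to finite quotients, every AC manifold with holonomy $G_2$ in the literature has cohomogeneity one and $b_2\le 1$, and its only known deformation is rescaling.

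In K\"ahler geometry the corresponding existence problem is settled by Yau's theorem and its AC versions \cite{Joy,vC,Got}: the classes that contain a Ricci-flat metric are exactly the K\"ahler classes. For holonomy $G_2$ there is a good local theory of the period map $\varphi\mapsto[\varphi]$, due to Joyce \cite{Joy} in the compact case and to Karigiannis and Lotay \cite{KL} in the AC case. Very little is known about its image; see \cite{Don}. Halverson and Morrison \cite{HM} proposed that the image should be a cone whose walls are detected by calibrated submanifolds of vanishing volume.

The present paper determines this image for an infinite family of AC manifolds, among structures with a $T^3$-symmetry. The local geometry of such structures was described by Madsen and Swann \cite{MS}. They have cohomogeneity four, and we do not solve the reduced equations. We use the torus action to exclude singular limits in a continuity method.

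\subsection{Main results}
The Bryant--Salamon metric on $S^3\times\R^4$ is asymptotic to the cone $C_0$ over the homogeneous nearly K\"ahler manifold $S^3\times S^3$. A maximal torus $T_0$ of its automorphism group has a circle orbit $\gamma$, whose stabiliser acts on the normal space $\C^3$ as the diagonal torus of $\SU(3)$. Let $\Gamma$ be a cyclic subgroup of this stabiliser, of odd order $n\geq3$, acting freely on $\C^3\setminus\{0\}$. The quotient $(S^3\times\R^4)/\Gamma$ is singular only along $\gamma$.

Let $X\to\C^3/\Gamma$ be a projective toric crepant resolution, and let $M_X$ be the manifold obtained by using $X$ to resolve the quotient along $\gamma$. The torus $T=T_0/\Gamma$ acts on $M_X$. We denote by $L_e$ the compact $3$-dimensional components of the fixed sets of its circle subgroups. There are finitely many of them.

\begin{introtheorem}\label{thm:A}
The manifold $M_X$ is simply connected, with $b_2=\frac{n-1}{2}$ and $b_3=\frac{n+1}{2}$. The $L_e$ can be oriented so that the following are equivalent for $\kappa\in H^3(M_X;\R)$:
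\begin{enumerate}[label=(\roman*)]
\item $\kappa$ contains a complete $T$-invariant torsion-free $G_2$-structure asymptotic to $C_0/\Gamma$;
\item one of $\kappa$ and $-\kappa$ is positive on every $L_e$.
\end{enumerate}
The positive classes form an open convex cone, isomorphic to the product of $\R_+$ with the K\"ahler cone of $X$. All the resulting metrics have holonomy $G_2$, and none has cohomogeneity one.
\end{introtheorem}

Gluing gives these metrics only when the exceptional set is very small. The rest of the cone is reached by a general compactness theorem.

Let $\Gamma\subset T_0$ now be any finite subgroup acting freely on $S^3\times S^3$, and put $C=C_0/\Gamma$. Let $M$ be a complete toric $G_2$-manifold asymptotic to $C$. Its non-free orbits form a trivalent graph, with the $L_e$ lying over the compact edges. Each $\kappa\in H^3(M;\R)$ determines a realisation $\G_\kappa$ of this graph by straight edges in $\R^3$, in which the edge $e$ has length proportional to $\langle\kappa,L_e\rangle$ (Section \ref{sec:periods}). We call $\kappa$ \emph{positive} if all these lengths are positive and $\G_\kappa$ is embedded.

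\begin{introtheorem}\label{thm:B}
Assume that the $L_e$ span $H_3(M;\R)$. Let $\varphi_i$ be complete invariant torsion-free $G_2$-structures on $M$, asymptotic to $C$, whose classes converge to a positive class $\kappa$. After applying equivariant diffeomorphisms, a subsequence converges smoothly on compact sets to a complete invariant torsion-free $G_2$-structure that is asymptotic to $C$ and lies in the class $\kappa$.
\end{introtheorem}

Call a positive class \emph{admissible} if it has no compactly supported representative.

\begin{introtheorem}\label{thm:C}
Assume that the $L_e$ span $H_3(M;\R)$. The admissible classes that contain a complete invariant torsion-free $G_2$-structure asymptotic to $C$ form a union of connected components of the set of admissible classes.
\end{introtheorem}

The proof of Theorem \ref{thm:B} has two parts. First, singularities can form only where the graph degenerates. We show this by renormalising the Lie algebra of the torus at every scale, and comparing the graph of a singular tangent cone with the graphs of the approximating manifolds. Second, the graph cannot shrink to a point while the geometry stays a definite distance from the cone. This is a Liouville theorem for the $3$-form that measures the failure of the metric to be conical.

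We prove existence only, and do not know whether the structure in a given class is unique. We also do not treat holonomy $\operatorname{Spin}(7)$, or instantons on the new backgrounds.

\section{Basic Setup}

\subsection{Toric $G_2$-manifolds}
For a $G_2$-structure $\varphi$ we write $\psi=\Theta(\varphi)=*_\varphi\varphi$. Let $T=\ft/2\pi\Lambda$ be a $3$-torus acting effectively on a torsion-free $G_2$-manifold $(M,\varphi)$ and preserving $\varphi$. We identify elements of $\ft$ with Killing fields.

The manifold is \emph{toric} if, for a basis $X_1,X_2,X_3$ of $\ft$, there is an invariant map $\m=(\nu_1,\nu_2,\nu_3,\mu):M\to\R^4$ with
\[
d\nu_k=\varphi(X_i,X_j,\cdot)\quad\text{for $(ijk)$ cyclic},\qquad d\mu=\psi(X_1,X_2,X_3,\cdot).
\]
Then $\varphi$ vanishes on the orbits. The function $\varphi(X_1,X_2,X_3)$ is always constant, so the toric condition is automatic if $b_1(M)=0$ and some orbit has dimension less than three. A change of basis acts linearly on $\m$. We regard $\nu$ as taking values in $\Lambda^2\ft^*\cong\ft$.

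\begin{theorem}[Madsen--Swann {\cite[Sections 2 and 4]{MS}}]\label{thm:MS}
Let $M$ be a toric $G_2$-manifold, not necessarily complete.
\begin{enumerate}[label=(\roman*)]
\item Stabilisers are connected, of dimension at most two. A circle stabiliser acts on the normal space $\C^2$ of its fixed set with weights $(1,-1)$. A $2$-dimensional stabiliser acts on the normal space of its orbit as the diagonal torus of $\SU(3)$.
\item The map $\m$ induces a local homeomorphism $M/T\to\R^4$.
\item The non-free orbits form a trivalent graph, whose vertices are the orbits with $2$-dimensional stabiliser. Along an edge, $\mu$ is constant and $\nu$ moves parallel to the primitive generator $u\in\Lambda$ of the stabiliser. At a vertex, the three outgoing vectors $u$ sum to zero, and any two form a basis of the lattice of the stabiliser.
\end{enumerate}
\end{theorem}

We call $u$ the \emph{label} of the edge. By (i), $|\nabla u|$ takes a universal value on the corresponding fixed set. This fixed set is associative. Unbounded edges are called \emph{legs}, and the union of the three edges at one vertex is called a \emph{tripod}.

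\subsection{The asymptotic cone}\label{sec:cone}
The nearly K\"ahler manifold $S^3\times S^3$, normalised by $\mathrm{Ric}=5g$, has Killing algebra $\mathfrak{su}(2)^3$. In suitable coordinates $(z_1,z_2,w_1,w_2)$ on $\C^2\times\C^2$, the maximal torus is
\[
T_0=\{t\in \mathrm U(1)^4 : t_1t_2t_3t_4=1\}.
\]
It has four non-free orbits $\{z_i=w_j=0\}$, and any three of their labels are linearly independent. We fix a finite subgroup $\Gamma\subset T_0$ acting freely, and write $\Sigma=(S^3\times S^3)/\Gamma$ and $C=C(\Sigma)$. The cone $C$ has holonomy $G_2$.

We need two spectral facts about $S^3\times S^3$.
\begin{enumerate}[label=(S\arabic*)]
\item The Laplacian on functions is the Casimir operator, with eigenvalue $\frac32\sum a_i(a_i+2)$ on the representation of highest weight $(a_1,a_2,a_3)$ \cite{MoS}. For a non-constant $T_0$-invariant eigenfunction all $a_i$ are even and at least two are non-zero. Its eigenvalue is thus at least $24$, which corresponds to a harmonic function of degree at least $3$ on the cone.
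\item On transverse traceless tensors, $\Delta_E=\nabla^*\nabla-2\mathring R$ has trivial kernel and exactly two negative eigenvalues, counted with multiplicity \cite{Sch}.
\end{enumerate}

A tensor on $C$ has \emph{rate} $\lambda$ if it is homogeneous and its norm is proportional to $r^\lambda$. The next lemma is a variant of computations in \cite{KL}.

\begin{lemma}\label{lem:rates}
An invariant, exact and coclosed form $\chi\in\Omega^3_{27}(C)$ of rate $\lambda\in(-\frac72,0]$ is zero.
\end{lemma}
\begin{proof}
We work on $C_0$, and at first assume only that $\chi$ is closed rather than exact. Write $\chi=h\cdot\varphi$, with $h$ symmetric and traceless. Then $h$ is divergence-free and $\Delta_Lh=0$. Hence $K=h(r\partial_r)$ is a harmonic, divergence-free vector field of rate $\lambda+1$.

A harmonic vector field of rate in $(-4,1]$ is a sum of the gradient of a harmonic function of degree at most $2$, a multiple of $r\partial_r$ and a Killing field of the link \cite[Section 2]{CT}. By (S1), $K$ is a Killing field of the link. If $K\neq0$, then $h(K)$ is a divergence-free field of rate $1$, so it has zero flux through the link. But this flux is $\int|K|^2$. Thus $K=0$.

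It follows that $h=r^{\lambda+2}h_0$, where $h_0$ is transverse traceless on the link and $\Delta_Eh_0=\lambda(\lambda+5)h_0$. This eigenvalue is non-positive.

The pullbacks of the harmonic $3$-forms of $S^3\times S^3$ are invariant, closed and coclosed, of rate $-3$. They have type $27$, since the cone has no harmonic functions or $1$-forms of that rate. By the above, they account for both negative eigenvalues in (S2). So $\chi=r^{\lambda+3}\beta$ with $\beta$ harmonic on the link. Such a form is exact only if $\beta=0$.
\end{proof}

\subsection{Toric limits}
Let $\cM$ be the class of complete toric $G_2$-manifolds \emph{asymptotic to $C$}, meaning that every tangent cone at infinity is isometric to $C$. By (S2) and Cheeger--Tian \cite{CT}, the metric then converges to $C$ at a polynomial rate, although we will not use this. The class $\cM$ is closed under rescaling. By Bishop--Gromov, there is $\theta>0$ such that every ball in every $M\in\cM$ satisfies $\vol B_r\geq\theta r^7$. In particular $\pi_1(M)$ is finite.

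\begin{lemma}\label{lem:clairaut}
Let $M\in\cM$, $q\in M$ and $0<\delta<R$. Every Killing field satisfies $\sup_{B_R(q)}|X|\leq c\sup_{B_\delta(q)}|X|$, where $c$ depends only on $R/\delta$ and $\theta$.
\end{lemma}
\begin{proof}
Let $x\in B_R(q)$. By Bishop's inequality, the initial directions $w$ of minimal geodesics from $x$ to $B_\delta(q)$ form a subset of the unit sphere of measure at least $7\theta(\delta/2R)^7$. The inner product of $X$ with the velocity of a geodesic is constant, so $|\langle X(x),w\rangle|\leq\sup_{B_\delta(q)}|X|$ for all these $w$. A set of definite measure cannot lie in an arbitrarily thin neighbourhood of an equator.
\end{proof}

Any sequence $(M_i,p_i)$ in $\cM$ has a subsequence with a pointed Gromov--Hausdorff limit $(Y,y)$. We use the following results of Anderson, Colding, Cheeger--Colding and Cheeger--Naber \cite{And,Col,CC,CN}.
\begin{itemize}
\item Volumes converge, and tangent cones at points and at infinity are metric cones.
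\item The regular set $\cR\subset Y$ is open, dense and connected, and its length metric agrees with that of $Y$. The convergence is smooth on $\cR$.
\item A singular cone splits off at most $\R^3$.
\end{itemize}
We pass to subsequences without comment. In particular, $\cR$ carries a limiting torsion-free $G_2$-structure.

A sequence of bases of $\ft$ is \emph{normalised} if the corresponding Killing fields converge on $\cR$ to linearly independent fields. Such bases exist: take them orthonormal for $|X|^2+|\nabla X|^2$ at points converging to a point of $\cR$, and use that a Killing field is determined by its $1$-jet through a linear ODE. The limits span a $3$-dimensional abelian algebra $\fa$, and the bases identify $\ft$ with $\fa$.

By Lemma \ref{lem:clairaut}, the fields are uniformly bounded on bounded sets. So their flows converge to an isometric action of $\fa$ on $Y$. The maps $\m_i$, computed in the normalised bases and with $\m_i(p_i)=0$, converge locally uniformly to a locally Lipschitz map $\m:Y\to\R^4$. We call $(Y,y,\fa,\m)$ a \emph{toric limit}. Independent commuting Killing fields are pointwise independent on a dense open set, and there $\ker d\m$ is the tangent space to the orbit.

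A \emph{blow-up} of $Y$ at $z$ is a limit of rescalings $s_j^{-1}(Y,y_j)$ with $y_j\to z$ and $s_j\to0$, taken with newly normalised bases. It is the toric limit of $s_j^{-1}M_{i(j)}$, with the same bases, whenever $i(j)$ grows fast enough. A blow-up of a blow-up is again a blow-up.

On the regular part of a cone, $\nabla(r\partial_r)=\mathrm{Id}$ and the curvature annihilates $\partial_r$. Hence every Killing field splits as
\begin{equation}\label{eq:split}
X=X_0+X_1,\qquad X_1=\nabla_{r\partial_r}X,
\end{equation}
where $X_0$ is parallel and $X_1$ is a dilation-invariant Killing field orthogonal to $\partial_r$.

\begin{lemma}\label{lem:persist}
Let $q\in\cR$ be a point at which a line in $\fa$, and no larger subspace, vanishes. Then $q$ is a limit of points of $M_i$ with circle stabiliser. The labels of any such sequence converge in $\fa$, up to sign, to a non-zero element that vanishes at $q$.
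\end{lemma}
\begin{proof}
Choose the basis so that $X_3(q)=0$. In $M_i$, let $Z$ be the component of $X_3$ orthogonal to $X_1$ and $X_2$. Since $\varphi(X_1,X_2,X_3)=0$, it is a section of the rank $4$ bundle $\langle X_1,X_2,X_1\times X_2\rangle^\perp$. In the limit this section vanishes transversally at $q$, because $\nabla X_3$ is invertible on the fibre. So it has nearby zeros in $M_i$. The labels converge because $|\nabla u|$ takes a universal value at the zeros of $u$.
\end{proof}

For $p\in M$, let $\delta_p(r)$ be the pointed Gromov--Hausdorff distance between $r^{-1}B_r(p)$ and the unit ball of $C$.

\begin{lemma}\label{lem:end}
There are $\epsilon,K>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item A toric limit that is a cone with vertex $y$ and $\delta_y(1)\leq\epsilon$ is isometric to $C$.
\item Let $M\in\cM$ satisfy $\delta_p(r)\leq\epsilon$ for all $r\geq1$. Outside a compact invariant domain in $B_1(p)$, the manifold $M$ is equivariantly a product with a half-line. This end contains no vertex and meets exactly four edges, any three of whose labels are independent. Use three of these labels as an orthonormal basis of $\ft$. Then, for $r\geq1$ and unit $X\in\ft$,
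\[
K^{-1}r\leq\sup_{B_r(p)}|X|\leq Kr,\qquad |\m-\m(p)|\geq K^{-1}r^3\ \text{ on }\partial B_r(p).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) As $\epsilon\to0$, the links converge smoothly to $\Sigma$. By (S2), the Einstein metric of $\Sigma$ is isolated in its moduli space \cite[12.66]{Bes}.

(ii) Consider a sequence with $\delta_{p_i}(1)\to0$. It converges smoothly on the punctured unit ball of $C$. By \eqref{eq:split}, $\fa$ is a Cartan subalgebra of $\mathfrak{su}(2)^3$. By Lemma \ref{lem:persist}, the annulus $\{\frac18<d(p_i,\cdot)<\frac12\}$ meets exactly four edges and no vertex, and the labels converge to those of $C$. So three of the labels form a normalised basis. The estimates at unit scale follow from Lemma \ref{lem:clairaut} and the fact that $\m\neq0$ on $\Sigma$.

The $T$-orbit of $p_i$ shrinks to a point. Averaging the radius function of $C$ over $T$ therefore gives an invariant function that is smoothly close to it on the annulus. The distance from $p_i$ increases along its gradient.

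For small $\epsilon$ these conclusions hold on the annuli of $M$ at every scale $r\geq1$. By continuity the four labels do not depend on $r$. Patching the gradients with an invariant partition of unity gives the product structure.
\end{proof}

We fix $\epsilon$, also taking it smaller than the distance between the unit balls of $C$ and $\R^7$.

\begin{corollary}\label{cor:homeo}
For $M\in\cM$, the map $\m$ induces a homeomorphism $M/T\to\R^4$. The graph $\G\subset\R^4$ is connected, with finitely many vertices and four legs.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:end}, applied after rescaling, the local homeomorphism $M/T\to\R^4$ is proper. It is therefore a covering, and so a homeomorphism. Balancing at the vertices shows that every component of $\G$ has legs, and that their outgoing labels sum to zero. Any three leg labels are independent, so there is only one component.
\end{proof}

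\begin{lemma}\label{lem:lattice}
Let $M_i\to Y$ be a toric limit. Write $\Lambda_i\subset\fa$ for the lattice of $M_i$, and $\Lambda_Y=\{w\in\fa:\exp(2\pi w)=\mathrm{id}_Y\}$. Then $\Lambda_Y$ is exactly the set of limits of sequences $w_i\in\Lambda_i$. If $w_i\to0$, then $w_i=0$ for large $i$.
\end{lemma}
\begin{proof}
Clearly such limits lie in $\Lambda_Y$. Choose $q\in\cR$ where $\fa$ is pointwise independent, and $q_i\to q$. For large $i$ the orbit of $q_i$ is free. Moreover, $X\mapsto\exp(X)q_i$ maps a fixed small ball in $\fa$ diffeomorphically onto a neighbourhood of $q_i$, of definite size, in the fibre of $\m_i$. This gives the last claim. If $w\in\Lambda_Y$, then $\exp(2\pi w)q_i$ lies in the same fibre as $q_i$ and at distance tending to zero. So it equals $\exp(2\pi v_i)q_i$ with $v_i\to0$, and $w-v_i\in\Lambda_i$.
\end{proof}

When a fixed basis of $\Lambda$ is normalised, $T$ itself acts on $Y$, effectively by Lemma \ref{lem:lattice}. The embeddings of compact invariant domains of $\cR$ into $M_i$ can then be chosen equivariant \cite{GK}.

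\subsection{Periods}\label{sec:periods}
Fix $(M,\varphi_0)\in\cM$ and a basis of $\Lambda$. For each compact edge $e$, let $L_e$ be the associative submanifold over it, oriented by $\varphi_0$. Direct the edge, and choose the sign of its label $u_e$ so that $\nu$ moves along $u_e$.

If $\sigma$ is an invariant closed $3$-form, the forms $\sigma(X_i,X_j,\cdot)$ have invariant primitives. The resulting map $M\to\ft$ changes along $e$ by
\[
\frac{1}{4\pi^2}\langle[\sigma],L_e\rangle\,u_e .
\]
So for every $\kappa\in H^3(M;\R)$, these vectors close up around each cycle of the graph. Together with the leg directions of $\varphi_0$, they define a map of the graph into $\ft$, up to translation. This is the realisation $\G_\kappa$ of the introduction.

Positivity and admissibility are open conditions. If $(M,\varphi)\in\cM$ and $[\varphi]$ is positive, then the graph of $\varphi$ is a translate of $\G_{[\varphi]}$, because balancing determines the directions of the legs.

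\section{Torsion-free structures -- Local existence}

The following is Joyce's perturbation argument \cite[Sections 10.3 and 11.6]{Joy}, adapted to complete manifolds. We write $\|\cdot\|=\|\cdot\|_{L^2}+\|\cdot\|_{C^{1,\alpha}}$.

\begin{lemma}\label{lem:joyce}
For every $K$ there is $\eta>0$ with the following property. Let $\varphi$ be a complete closed $G_2$-structure with injectivity radius at least $K^{-1}$, and with $|\nabla^j\mathrm{Rm}|+|\nabla^{j+1}\varphi|\leq K$ for $j\leq3$. Let $\vartheta$ be a compactly supported $4$-form with $d\vartheta=d\psi$ and $\|\vartheta\|\leq\eta$. Then there is a smooth exact form $\chi$, tending to zero at infinity, such that $\varphi+\chi$ is torsion-free. It is invariant under the automorphisms of $(\varphi,\vartheta)$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the orthogonal projection onto the $L^2$-closure of $d\Omega^2_c$. The form $\Pi\beta$ is closed and $d^*\Pi\beta=d^*\beta$, so Schauder estimates on balls of fixed size give $\|\Pi\beta\|\leq c\|\beta\|$. For small $\chi$,
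\[
\Theta(\varphi+\chi)=\psi-*\chi+f\psi+a\wedge\varphi+Q(\chi),
\]
where $f\psi=\frac73*\pi_1\chi$, $a\wedge\varphi=2*\pi_7\chi$, and $Q$ vanishes to second order. For small $\eta$, the contraction principle gives a unique small solution of
\[
\chi=\Pi*\bigl(\vartheta+f\vartheta+Q(\chi)\bigr),
\]
and $\|\chi\|\leq c\eta$. Uniqueness gives invariance. The form $\chi$ pairs to zero with closed compactly supported $4$-forms, so it is exact. It tends to zero at infinity, since it is in $L^2$ and has bounded derivative. By elliptic regularity it is smooth, with $\nabla\chi\in L^2$.

Since $\varphi$ and $\psi-\vartheta$ are closed, the equation gives
\[
d\Theta(\varphi+\chi)=df\wedge(\psi-\vartheta)+da\wedge\varphi .
\]
As $\varphi+\chi$ is closed, the left side has no component of type $7$ with respect to $\varphi+\chi$ \cite{Bry}. Hence
\[
|\pi_7(df\wedge\psi+da\wedge\varphi)|\leq c\eta\,(|df|+|da|).
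\]
By Stokes' theorem, $\int da\wedge da\wedge\varphi=0$ and $\int df\wedge da\wedge(\psi-\vartheta)=0$. The first identity says that $\|da\|_{L^2}^2=3\|\pi_7da\|_{L^2}^2$. The second says that $df\wedge\psi$ and $da\wedge\varphi$ are $L^2$-orthogonal, up to an error $c\eta\|df\|_{L^2}\|da\|_{L^2}$. Therefore
\[
\|df\|_{L^2}^2+\|da\|_{L^2}^2\leq c\eta\,\bigl(\|df\|_{L^2}^2+\|da\|_{L^2}^2\bigr).
\]
For small $\eta$ both terms vanish, and $d\Theta(\varphi+\chi)=0$.
\end{proof}

Since $\chi$ tends to zero, the new metric is complete and has the same tangent cones at infinity.

\begin{proposition}\label{prop:open}
Let $(M,\varphi)\in\cM$, and suppose that $[\varphi]$ has no compactly supported representative. Then every class near $[\varphi]$ contains an invariant structure $\varphi'$ with $(M,\varphi')\in\cM$.
\end{proposition}
\begin{proof}
By Poincar\'e duality, the image of $H^3(M;\R)$ in $H^3(\Sigma;\R)=\R^2$ is a line. So $H^3(M;\R)$ is spanned by $[\varphi]$ and the compactly supported classes. Choose invariant compactly supported forms representing a basis of the latter. A class near $[\varphi]$ is a positive multiple of $[\varphi+\sigma]$, where $\sigma$ is a small combination of these forms. Apply Lemma \ref{lem:joyce} to $\varphi+\sigma$ with $\vartheta=\Theta(\varphi+\sigma)-\Theta(\varphi)$, and rescale.
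\end{proof}

\section{Bubbling phenomena}

We now show that a singular point of a toric limit forces the graphs to degenerate.

\subsection{Homogeneous cones}
Let $(Y,y)$ be a toric limit that is a cone with vertex $y$. We call it \emph{homogeneous} if $\fa=\fa_0\oplus\fa_1$, where $\fa_0$ and $\fa_1$ consist of fields of the two types in \eqref{eq:split}. Blowing up any cone at its vertex produces a homogeneous one, since the rescaling replaces $X_0+X_1$ by $X_0$ whenever $X_0\neq0$.

In a homogeneous cone, the orbits of $\fa_0$ are lines. Indeed, for a unit field $X_0$, the $1$-Lipschitz function $\langle X_0,r\partial_r\rangle$ increases at unit rate along them. By the splitting theorem, $Y=E\times Y'$, where $E=\exp(\fa_0)y$ is Euclidean. For $X_0\in\fa_0$ and $X_1\in\fa_1$, the function $\langle X_0,X_1\rangle$ is constant and homogeneous of degree one, hence zero. So $\fa_1$ acts on $Y'$. In an adapted basis, each component of $\m$ is homogeneous of positive degree.

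\begin{lemma}\label{lem:zero}
In a homogeneous cone, $\m^{-1}(0)=E$.
\end{lemma}
\begin{proof}
Otherwise $\m$ vanishes along a ray in $Y'$. Take a tangent cone at an interior point of this ray. It splits off a line, whose unit field $\xi$ is the limit of the gradients of the distance from $E$. These gradients are orthogonal to $\fa$, so $\xi$ is orthogonal to the new algebra. The new map $\m$ is a limit of linear images of the old one, so it vanishes on the line through the base point.

A Killing field orthogonal to the parallel field $\xi$ commutes with it. Hence $d\m(\xi)$ is constant on the regular set. By continuity of $\m$ and density of the regular set, this constant is zero. But at a generic point $\ker d\m$ is the tangent space to the orbit, which is orthogonal to $\xi$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:proper}
Let $(M_i,p_i)$ converge to a homogeneous cone. For every closed ball $B\subset\R^4$ about the origin there is $R$ such that $\m_i^{-1}(B)\subset T\cdot B_R(p_i)$ for large $i$.
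\end{lemma}
\begin{proof}
By Lemma \ref{lem:zero} and homogeneity, there is $R$ such that $\m\notin B$ at all points at distance at least $R$ from $E$. The set $\m_i^{-1}(B)$ is connected by Corollary \ref{cor:homeo}. If the claim fails, it contains a point at distance exactly $R$ from the orbit $Tp_i$. We may move this point so that it is also at distance $R$ from $p_i$. Every point of $E$ is a limit of points of $Tp_i$. So the limit point is at distance at least $R$ from $E$ and is mapped into $B$, a contradiction.
\end{proof}

\subsection{Singular cones}
Let $B$ be the ball of radius $2$ about the origin in $\R^4$.

\begin{proposition}\label{prop:singular}
Let $z$ be a singular point of a toric limit. There is a blow-up $Y$ at $z$ that is a homogeneous cone and has the following property. For any sequence $M_i$ converging to $Y$, one of the following holds for large $i$, in the normalised coordinates.
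\begin{enumerate}[label=(\roman*)]
\item The ball $B$ meets two distinct parallel edges of $\G_i$.
\item The set $\G_i\cap B$ is not contained in a tripod. Moreover, $B$ meets two edges whose labels converge to non-parallel vectors, and which lie on lines whose distance from the origin tends to zero.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: choice of the cone.} Taking iterated tangent cones, we reach a singular homogeneous cone $Y=\R^k\times C(L)$, where $k\leq3$ and $L$ is smooth and not the round sphere. Its singular set is $\R^k$. If $\fa_1$ acts non-trivially on $\R^k$, we blow up at a point of $\R^k$ that it moves. This gives the same space with a larger $\fa_0$. So we may assume that $\fa_1$ acts trivially on $\R^k$.

By Obata's theorem, $C(L)$ has no parallel vector field. The parallel fields on $\cR$ are closed under the cross product, so $k\in\{0,1,3\}$.

If $k=3$, then $\R^3$ is associative and $C(L)=\C^2/\Gamma'$ with $\Gamma'\subset\SU(2)$. Since $\varphi$ vanishes on orbits, $\dim\fa_0\leq2$. The algebra $\fa_1$ is an abelian subalgebra of the centraliser of $\Gamma'$ in $\mathfrak{su}(2)$. Hence $\dim\fa_0=2$, and $\fa_1$ generates a circle containing $\Gamma'=\Z_N$, where $N\geq2$.

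If $k\leq1$, let $S$ be the closure of $\exp\fa_1$ in the isometry group of $L$. Suppose that $\R^k\oplus\operatorname{Lie}S$ contained four independent homogeneous fields. The values of $\varphi$ and $\psi$ on them would be constant and homogeneous of positive degree, hence zero. This is impossible, because a $4$-plane on which $\varphi$ vanishes is coassociative. So $\fa_0=\R^k$, and $\exp\fa_1=S$ is a torus of rank $3-k$.

\emph{Step 2: the case $k=3$.} Here $\m$ consists of a linear coordinate on $\R^3$ and the hyperk\"ahler moment map of $\C^2/\Z_N$. Let $D\subset B$ be a flat $3$-disc, transverse to the image of the singular set, meeting it at an interior point, and transverse to all the graphs $\G_i$. Write $\Lambda_Y=\Z w$, and choose $w_i\in\Lambda_i$ converging to $w$, by Lemma \ref{lem:lattice}. The $w_i$ are primitive for large $i$, by the same lemma.

By Lemma \ref{lem:proper}, the orbits over $\partial D$ pass through the region of smooth convergence, so they are free for large $i$. The Chern class of this torus bundle lies in $\Lambda_i$. It is computed by the curvature of the connection orthogonal to the orbits, so it converges to $\pm Nw$. By Lemma \ref{lem:lattice} it equals $\pm Nw_i$. It is also the sum, with signs, of the labels of the edges that cross $D$.

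We claim that for large $i$ each of these labels is $\pm w_i$. Let $u_i$ be one that is not. By Lemma \ref{lem:proper}, its circle fixes a point $x_i$ at bounded distance from $p_i$. Since $u_i$ is not parallel to $w_i$, some real multiple of $u_i$ is at distance $1$ from $\R w_i$. Modulo $2\pi\Z w_i$ this multiple is bounded. So we obtain elements of $T$ that fix $x_i$ and converge to an isometry of $Y$ with non-zero translation part. That isometry has no fixed point, which proves the claim.

At least $N\geq2$ edges with label $\pm w_i$ therefore cross $D$. A straight edge crosses $D$ at most once, so (i) holds.

\emph{Step 3: the case $k\leq1$.} Theorem \ref{thm:MS} applies to $\cR$, after dividing by a lattice of translations if $k=1$. By Lemma \ref{lem:zero} and homogeneity, $\m$ induces a proper local homeomorphism $\cR/\exp\fa\to\R^4\setminus\{0\}$. It is therefore a homeomorphism, and $L/S\cong S^3$. The graph of $\cR$ is dilation-invariant, so it consists of finitely many rays from the origin.

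The labels of these rays span $\fa_1$. Otherwise the stabilisers generate a proper subtorus $S'\subset S$. Then $L/S'$ is a principal torus bundle over $S^3$, hence trivial, and $\pi_1(L)$ is infinite. This contradicts Myers' theorem. In particular there are two non-parallel rays, and Lemma \ref{lem:persist} gives the second assertion of (ii).

Suppose that $\G_i\cap B$ is contained in a tripod for infinitely many $i$. Its vertex is the intersection of the two lines just found, so it tends to the origin. Hence all three edges cross the unit sphere. By Lemma \ref{lem:proper}, the corresponding orbits converge to non-free orbits in $\cR$. By Lemma \ref{lem:persist}, $\cR$ has exactly three rays, and their labels are the limits of the labels of the tripod. These labels are coplanar, so $k=1$.

Thus $C(L)$ is a Calabi--Yau cone of complex dimension $3$, and $S$ is a $2$-torus preserving its holomorphic volume form $\Omega$. The Reeb field commutes with $S$ and does not preserve $\Omega$. Together they generate a $3$-torus, so $C(L)$ is a toric K\"ahler cone. Each extremal ray of its moment cone gives a different non-free $S$-orbit in $L$, so there are exactly three extremal rays. Consequently $C(L)$ is isomorphic to $\C^3/\Gamma'$ as a toric variety \cite{Ler,MSY}.

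The coordinates on $\C^3$ are harmonic functions on the covering cone, of degrees $d_1,d_2,d_3$. Since $\Omega$ has degree $3$, we have $d_1+d_2+d_3=3$. Lichnerowicz's estimate gives $d_j\geq1$, as in \cite{GMSY}. So $d_j=1$, and the cone is flat by Obata's theorem.

As $Y$ is singular, $\Gamma'$ is non-trivial. The labels of $\C^3/\Gamma'$ span a sublattice of index $|\Gamma'|$ in $\Lambda_Y$. By Lemma \ref{lem:lattice}, some element of $\Lambda_i$ is then a rational, but not an integral, combination of two labels of the tripod. This contradicts Theorem \ref{thm:MS}(iii), and (ii) follows.
\end{proof}

\begin{corollary}\label{cor:regular}
Let $M_i\to Y$ be a toric limit along which a fixed basis of $\Lambda$ is normalised, and let $z\in Y$. Suppose that $\m(z)$ has a neighbourhood in which $\G_i$ is contained in a tripod for all large $i$. Then $z$ is regular.
\end{corollary}
\begin{proof}
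Otherwise take the blow-up of Proposition \ref{prop:singular}. By Lemma \ref{lem:proper}, the ball $B$ in the coordinates of the blow-up corresponds to orbits that converge to the orbit of $z$. In the fixed coordinates it therefore shrinks to $\m(z)$. So the part of the graph in $B$ lies in a tripod. This excludes both alternatives, since a tripod has no parallel edges.
\end{proof}

\section{The conical limit}

In this section $M$ is a fixed $T$-manifold, $p\in M$ is a point over a vertex, and $(M,\varphi_i)\in\cM$. We assume that $\delta_p(r)\leq\epsilon$ for all $r\geq1$ and all $i$. Let $(Y,y)$ be the limit of $M_i=(M,\varphi_i)$, based at $p$.

By Lemmas \ref{lem:clairaut} and \ref{lem:end}, a fixed basis of $\Lambda$ is normalised, and we use it throughout. The map $\m:Y\to\R^4$ is proper, and $Y$ is asymptotic to $C$.

\begin{proposition}\label{prop:cone}
If the lengths of all compact edges of $\G_i$ tend to zero, then $Y$ is isometric to $C$, with vertex $y$.
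\end{proposition}

We assume this hypothesis for the rest of the section. The graphs $\G_i$ then converge to four distinct rays from the origin.

\begin{lemma}\label{lem:tip}
The point $y$ is fixed by $T$, and $\m^{-1}(0)=\{y\}$. The space $Y^*=Y\setminus\{y\}$ is smooth, and every tangent cone at $y$ has a smooth link.
\end{lemma}
\begin{proof}
By Corollary \ref{cor:regular}, $Y$ is regular wherever $\m\neq0$.

Let $\m(z)=0$, and choose $z_i\to z$. Take a homogeneous cone that is a limit of $s_j^{-1}(Y,y)$, and represent it by $s_j^{-1}M_{i(j)}$. If $i(j)$ grows fast enough, the image of $z_{i(j)}$ in the normalised coordinates tends to zero. By Lemma \ref{lem:proper}, $z_{i(j)}$ lies within distance $Rs_j$ of the orbit $Tp$. Hence $z\in Ty$, and $\m^{-1}(0)$ is a single orbit.

The points over the vertices of $\G_i$ stay in $B_1(p)$ and converge to this orbit. So its stabiliser contains the circles of all four legs, which generate $T$. This proves the first two assertions and the smoothness of $Y^*$.

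Suppose that a tangent cone at $y$ has a singular point on its link. Proposition \ref{prop:singular} then gives a blow-up $\lim s_j^{-1}(Y,y_j)$ with $d(y_j,y)/s_j\to\infty$. Choose $i(j)$ so large that the compact part of $\G_{i(j)}$ has diameter tending to zero in the normalised coordinates. By Lemma \ref{lem:proper}, this compact part leaves every bounded set, so $B$ meets only legs.

No two legs are parallel, which excludes alternative (i). In alternative (ii), two legs lie on lines that pass close to the origin at a definite angle. Their initial points are close to each other, so both are close to the origin. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:exact}
The forms $\varphi$ and $\psi$ are exact on $Y^*$.
\end{lemma}
\begin{proof}
The map $\m$ induces a proper local homeomorphism, hence a homeomorphism, from $Y^*/T$ to $\R^4\setminus\{0\}$. By Lemma \ref{lem:persist}, the graph consists of the four rays.

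The sheaf $R^q\m_*\R$ is the subsheaf of the constant sheaf $\Lambda^q\ft^*$ with stalks $\Lambda^q(\ft/\ft_x)^*$, where $\ft_x$ is the stabiliser algebra. It is therefore pulled back from $S^3$ by radial projection. By the Leray spectral sequence, restriction to the end gives an isomorphism $H^*(Y^*;\R)\cong H^*(\Sigma;\R)$. In particular $H^4(Y^*;\R)=0$, and $\psi$ is exact.

Far out, $Y$ is equivariantly diffeomorphic to the end of $C$. The group $H_3(\Sigma;\R)$ is spanned by the images of $S^3\times\{(0,1)\}$ and $\{(0,1)\}\times S^3$. Each of these spheres is swept out by the $2$-torus generated by two labels $u$ and $u'$, along a path joining the corresponding non-free orbits.

The period of $\varphi$ over such a sphere is proportional to the change along the path of the component of $\nu$ with differential $\varphi(u,u',\cdot)$. This component vanishes on both rays, since they start at the origin and are parallel to $u$ and $u'$. So $\varphi$ is exact.
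\end{proof}

Let $\mathcal H(s)$ be the space of invariant $L^2$ forms $\chi\in\Omega^3_{27}(B_s(y)\setminus\{y\})$ such that both $\chi$ and $*\chi$ are exact. Put
\[
\mathcal E(s)=\int_{B_s(y)}|\chi|^2 .
\]

\begin{lemma}\label{lem:growth}
There is $s_0$ such that $\mathcal E(s)\leq2^{-7}\mathcal E(2s)$ for all $s\geq s_0$ and all $\chi\in\mathcal H(2s)$.
\end{lemma}
\begin{proof}
Write $A_s=B_s(y)\setminus B_{s/2}(y)$. We first show that, for all large $s$ and all $\chi\in\mathcal H(s)$,
\begin{equation}\label{eq:hole}
\mathcal E(s/2)\leq c\int_{A_s}|\chi|^2 .
\end{equation}
Choose $\delta_j\to0$ along which $Y$ converges to a tangent cone at $y$. By Lemma \ref{lem:tip}, this cone has a smooth link. So the annuli $A_{\delta_j}$, as well as the annuli $A_s$ for large $s$, contain slightly smaller smooth annuli that are uniformly bi-Lipschitz to fixed ones after rescaling. On such an annulus at scale $\delta$, the form $\chi$ has a primitive $\alpha'$ with $\|\alpha'\|_{L^2}\leq c\delta\|\chi\|_{L^2}$.

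Let $f$ be a cut-off function that equals $1$ between the annuli at scales $\delta_j$ and $s$, with $df$ supported in those two annuli. If $\chi=d\alpha$, then
\[
\int f|\chi|^2=-\int df\wedge\alpha\wedge*\chi .
\]
On each annulus we may replace $\alpha$ by $\alpha'$, because $\alpha-\alpha'$ is closed and $*\chi$ is exact. The right side is thus at most $c\int_{A_s\cup A_{\delta_j}}|\chi|^2$. Letting $j\to\infty$ gives \eqref{eq:hole}.

Suppose that the lemma fails for forms $\chi_j$ at scales $s_j\to\infty$. Rescale so that $s_j=1$ and $\mathcal E(1)=1$; then $\mathcal E(2)<2^7$. By elliptic estimates, the $\chi_j$ converge smoothly on the punctured ball of radius $2$ in $C$. The limit $\chi$ is invariant, exact, coclosed, of type $27$ and in $L^2$. By \eqref{eq:hole}, no mass concentrates at the vertex. So $\chi$ has $\mathcal E(1)=1$ and $\mathcal E(2)\leq2^7$.

On a cone, the equation $(d+d^*)\chi=0$ takes the form $r\partial_r\chi=A\chi$, where $A$ is a self-adjoint elliptic operator on the link. Hence $\chi$ is a sum of homogeneous solutions that are orthogonal on each level set of $r$. They inherit the properties of $\chi$, and their rates exceed $-\frac72$ because $\chi\in L^2$. By Lemma \ref{lem:rates}, all the rates are positive. This gives $\mathcal E(2)>2^7\mathcal E(1)$, a contradiction.
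\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
For large $R$, and $i$ large depending on $R$, choose an invariant domain $D\subset M_i$ whose boundary is smoothly close to the level set $\{r=R\}$ of $C$, as in Lemma \ref{lem:end}. Solve $\operatorname{div}\nabla\rho=7$ in $D$ with $\rho=0$ on $\partial D$. The solution is invariant.

We estimate its Hessian following Ros \cite{Ros}. Let $H$ be the mean curvature of $\partial D$. Reilly's formula and the identity $\int_{\partial D}\partial_n\rho=7\vol D$ give
\[
\int_D|\nabla^2\rho-g|^2=42\vol D-\int_{\partial D}H(\partial_n\rho)^2\leq42\vol D-\frac{49(\vol D)^2}{\int_{\partial D}H^{-1}} .
\]
The last expression vanishes on the cone. By volume convergence it is $o(R^7)$ as $R\to\infty$.

The manifold $Y^*$ is real analytic and asymptotic to $C$, so no open subset carries a parallel vector field. Hence a sequence of gradient fields of divergence $7$, whose derivatives are bounded in $L^2_{\mathrm{loc}}$, is locally bounded: otherwise a normalised subsequence would converge to a parallel field. Such a sequence therefore subconverges smoothly. Letting $i\to\infty$, we obtain invariant gradient fields $V_R$ on $B_{R/2}(y)\setminus\{y\}$ with
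\[
\operatorname{div}V_R=7,\qquad \int|\nabla V_R-\mathrm{Id}|^2=o(R^7).
\]

Put $\chi_R=\mathcal L_{V_R}\varphi-3\varphi=(\nabla V_R-\mathrm{Id})\cdot\varphi$. This form has type $27$, and its norm is a fixed multiple of $|\nabla V_R-\mathrm{Id}|$. The derivative of $\Theta$ is $-*$ on $\Lambda^3_{27}$, so $*\chi_R=4\psi-\mathcal L_{V_R}\psi$. By Lemma \ref{lem:exact}, $\chi_R\in\mathcal H(R/2)$.

Iterating Lemma \ref{lem:growth} shows that, for each fixed $s\geq s_0$, the form $\chi_R$ tends to zero in $L^2(B_s(y))$ as $R\to\infty$. So the fields $V_R$ subconverge to a field $V$ on $Y^*$ with $\nabla V=\mathrm{Id}$.

The function $|V|$ is $1$-Lipschitz and extends to $y$. If $|V|(y)>0$, then a tangent cone at $y$ carries a parallel field. Its link is smooth, so it is $\R^7$. But $T$ fixes $y$, and $G_2$ has rank two. Hence $|V|(y)=0$.

The field $V$ has no zero in $Y^*$, since the metric would be flat near such a zero. Along the flow of $-V/|V|$ the function $|V|$ decreases at unit rate, so every flow line reaches $y$. Thus $|V|=d(y,\cdot)$ and $\nabla^2d(y,\cdot)^2=2g$. So $Y$ is a cone with vertex $y$, and it coincides with its tangent cone at infinity.
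\end{proof}

\section{The moduli space of toric $G_2$-structures}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix $p$ over a vertex. For each $\varphi_i$, the function $\delta_p(r)$ is continuous, tends to zero as $r\to\infty$, and exceeds $\epsilon$ for small $r$. Rescale so that the largest solution of $\delta_p(r)=\epsilon$ is $r=1$, and write the rescaled structure as $\lambda_i\varphi_i$. We are now in the setting of the previous section, and the limit $(Y,y)$ satisfies $\delta_y(1)=\epsilon$.

By Lemma \ref{lem:end}, the points over the vertices lie in $B_1(p)$, where $\m_i$ is uniformly Lipschitz. The lengths of the compact edges are therefore bounded. Since $[\varphi_i]$ converges to a positive class, $\lambda_i$ is bounded, and we may assume $\lambda_i\to\lambda$. If $\lambda=0$, Proposition \ref{prop:cone} gives $\delta_y(1)=0$, which is false. So $\lambda>0$.

The graphs converge to the embedded trivalent graph $\G_{\lambda\kappa}$. Every point of $\R^4$ thus has a neighbourhood in which $\G_i$ is contained in a tripod for large $i$. By Corollary \ref{cor:regular}, $Y$ is smooth. Hence $Y\in\cM$, and the convergence is smooth and equivariant on compact sets.

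By Lemma \ref{lem:end}, large invariant domains of $Y$, and their images in $M$, have complements that are equivariantly products. So the embeddings of these domains extend to equivariant diffeomorphisms $f_i:Y\to M$, and $f_i^*(\lambda_i\varphi_i)$ converges to the structure $\varphi_Y$ of $Y$.

Along a subsequence, the $f_i$ induce the same bijection between the oriented submanifolds $L_e$. These span $H_3$, so all the $f_i$ induce the same map on $H^3$. Identify $Y$ with $M$ by one of them. Then $[\varphi_Y]=\lambda\kappa$, and $\lambda^{-1}\varphi_Y$ is the required limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Inside the set of admissible classes, the realised classes form an open subset by Proposition \ref{prop:open} and a closed subset by Theorem \ref{thm:B}.
\end{proof}

\section{Resolved Bryant--Salamon quotients}

It remains to prove Theorem \ref{thm:A}.

\subsection{The manifolds}
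The graph of the Bryant--Salamon manifold $S^3\times\R^4$ has two vertices joined by one edge, which lies under the zero section \cite{MS}. Let $u_1,u_2$ be the labels of the legs at the vertex $\gamma$, and $u_3,u_4$ those at the other vertex. Then $u_1,u_2,u_3$ is a basis of the lattice of $T_0$, and $u_1+u_2+u_3+u_4=0$. The stabilisers of the two vertices therefore meet in the circle generated by $u_1+u_2$.

The group $\Gamma$ meets this circle, and the circles of $u_1$ and $u_2$, trivially. So it acts freely away from $\gamma$, and in particular on the link.

The orbit $\gamma$ is a closed geodesic. Its normal holonomy lies in $\SU(3)$ and commutes with the stabiliser, so it is diagonal. In Fermi coordinates, a neighbourhood of $\gamma$ in the quotient is equivariantly a neighbourhood of the core circle in $(\R\times\C^3/\Gamma)/\Z$. Here $\Z$ acts by a translation of the coordinate $x$ on $\R$, together with a diagonal element. Replacing $\C^3/\Gamma$ by $X$ defines $M_X$.

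The resolution $X$ is simply connected, so van Kampen's theorem shows that $M_X$ is simply connected. It has $\frac{n-1}{2}$ exceptional divisors $E_a$, whose classes form a basis of $H^2(X;\R)$. The Mayer--Vietoris sequence gives
\[
H^2(M_X;\R)\cong H^2(X;\R),\qquad H^3(M_X;\R)\cong\R\oplus H^2(X;\R).
\]
The submanifolds $L_e$ are the products of the circle with the compact toric curves of $X$, together with the proper transform $L_0$ of the zero section. They span $H_3(M_X;\R)$.

\subsection{One solution}
Choose a Ricci-flat ALE K\"ahler metric on $X$ \cite[Theorem 8.2.3]{Joy}. It is torus-invariant by uniqueness. Scale its lengths by a small factor $t$. Outside a compact set its K\"ahler form is $\omega_t=\omega_{\mathrm{flat}}+dd^cv_t$, where $\nabla^jv_t=O(t^6r^{-4-j})$.

The structure $dx\wedge\omega_t+\operatorname{Re}\Omega$ on $(\R\times X)/\Z$ is torsion-free. Its $3$-form and $4$-form differ from the flat ones by exact forms, with invariant primitives of size $O(t^6r^{-5})$. In Fermi coordinates, the Bryant--Salamon forms differ from the flat ones by $O(r^2)$. The radial Poincar\'e lemma gives invariant primitives of size $O(r^3)$ for these differences. The corresponding derivative estimates hold in both cases.

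Cutting off all these primitives on the annulus $t^{3/4}\leq r\leq2t^{3/4}$ gives an invariant closed $G_2$-structure $\varphi^t$ and an invariant closed $4$-form $\psi^t$ on $M_X$. The form $\vartheta=\Theta(\varphi^t)-\psi^t$ is supported on this annulus, where it has size
\[
O(r^2+t^6r^{-6})=O(t^{3/2}).
\]
The annulus has volume $O(t^{9/2})$, so $\|\vartheta\|_{L^2}=O(t^{15/4})$.

After rescaling lengths by $t^{-1}$, the geometry is uniformly bounded and $\|\vartheta\|=O(t^{1/4})$. For small $t$, Lemma \ref{lem:joyce} gives an invariant torsion-free structure $\varphi_0$ with $(M_X,\varphi_0)\in\cM$. We orient the $L_e$ by $\varphi_0$.

\subsection{Proof of Theorem \ref{thm:A}}
A class $\kappa$ is determined by $\ell=\langle\kappa,L_0\rangle$ and by the class $\varpi\in H^2(X;\R)$ that records its periods on the other $L_e$. It is positive on all the $L_e$ exactly when $\ell>0$ and $\varpi$ is K\"ahler. These classes form a convex cone $\mathcal K$, which contains $[\varphi_0]$. We check that every $\kappa\in\mathcal K$ is admissible.

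The graph $\G_\kappa$ is obtained from the toric diagram of $(X,\varpi)$, which is an embedded planar graph with three legs. One leg is cut at a length proportional to $\ell$, and two new legs, in the directions $u_3$ and $u_4$, are attached at its end. They leave the plane at once. So $\G_\kappa$ is embedded.

The compactly supported classes form a hyperplane, spanned by the classes $[dx]\cup[E_a]$. Suppose that $\kappa=[dx]\cup\sum c_a[E_a]$ and that $\varpi$ is K\"ahler. The $c_a$ are then the values, at the interior lattice points of the toric triangle, of a strictly convex piecewise linear function that vanishes at the corners. So every $c_a$ is negative. Near the exceptional set, $L_0$ is the product of the circle with a non-compact toric curve. This curve meets one of the $E_a$ and is contained in none of them. Hence $\ell<0$, and $\kappa\notin\mathcal K$.

By Theorem \ref{thm:C}, every class in $\mathcal K$ is realised. Replacing $\varphi$ by $-\varphi$ realises $-\mathcal K$. This proves that (ii) implies (i).

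Conversely, let $\varphi$ be any invariant torsion-free structure on $M_X$. It calibrates each $L_e$ with one of its two orientations. At a vertex orbit, the three calibrated orientations are determined by an orientation of the orbit and a complex structure on the normal space for which the weights sum to zero. There are only two such complex structures, and they are conjugate. So the three orientations either all agree with those of $\varphi_0$ or are all opposite. The graph is connected, so $\pm[\varphi]\in\mathcal K$.

The metrics have holonomy $G_2$ because their asymptotic cone does. Finally, normalising a basis of all Killing fields along a blow-down shows that the isometry group has dimension at most that of the centraliser of $\Gamma$ in $\mathfrak{su}(2)^3$. Two of the three positive roots restrict to the stabiliser of $\gamma$ as the weight, up to sign, of the normal direction to $\gamma$ inside $S^3$. This weight is non-trivial on $\Gamma$. The centraliser thus has dimension at most five, so there is no $6$-dimensional orbit. \qed

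\end{document}
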